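\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\GNP}{\mathrm{GNP}}
\newcommand{\HP}{\mathrm{HP}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tp}{top}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{propo}{Proposition}[section]

\title[Newton polygons of random character sums.]{Newton polygons of random character sums and Sturmian weights.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Newton polygons of $L$-functions of exponential sums in one variable, over a fixed finite field of characteristic $p$, as the degree tends to infinity. For almost every Laurent polynomial the slopes follow an explicit law, which depends only on $p$. It differs from the uniform law given by the Hodge polygon: it is purely atomic, and every rational number between $0$ and $1$ is a slope with positive frequency. In characteristic two, for instance, the frequency of the slope $1/2$ is $2/9$. More precisely, the polygon of a random polynomial contains any given side of the generic polygon, up to a defect which is bounded in probability.
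\end{abstract}

\subjclass{11M38, 11T23, 14F30}
\keywords{Character sums, $L$-functions, Newton polygons, Artin--Schreier curves, Sturmian sequences}
\maketitle

\tableofcontents

\section{Introduction}

Let $\F_q$ be a field with $q=p^a$ elements, and $\zeta\in\overline{\Q}_p$ a primitive $p$-th root of unity. Fix integers $d\geq d'\geq 0$, with $d$ prime to $p$ and $d'$ either zero or prime to $p$. Put $\Delta=[-d',d]$ and $V=d+d'$. Let $\M$ be the finite set of Laurent polynomials
$$f(x)=\sum_{-d'\leq i\leq d,\ i\neq 0}a_ix^i\in\F_q[x,x^{-1}]$$
with $a_d\neq0$, and with $a_{-d'}\neq 0$ if $d'>0$. To such a polynomial are attached the sums and the $L$-function
$$S_r(f)=\sum_{x\in\F_{q^r}^\times}\zeta^{\Tr_{\F_{q^r}/\F_p}f(x)},\qquad L(f;T)=\exp\Big(\sum_{r\geq1}S_r(f)\frac{T^r}{r}\Big).$$
By Weil's work \cite{We}, $L(f;T)$ is a polynomial of degree $V$ over $\Z[\zeta]$. Its reciprocal roots have complex modulus $\sqrt q$, except for one root equal to $1$ when $d'=0$. Their $q$-adic valuations $s_1\leq\dots\leq s_V$ are the slopes of the Newton polygon $\NP_q(f)$. We ask what these slopes are for a typical $f$.

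Two lower bounds are classical. The first is the Hodge polygon $\HP(\Delta)$ of Robba \cite{Ro} and Adolphson--Sperber \cite{AS}, whose slopes become uniformly distributed in $[0,1]$ as $d$ grows. The second is the generic Newton polygon $\GNP(\Delta,p)$. By Grothendieck's specialization theorem \cite{Ka}, it lies below every $\NP_q(f)$, for every power $q$ of $p$, and it is attained on a dense open set of polynomials over $\overline{\F}_p$.

Most of the literature takes $p$ large compared with $d$. The generic polygon is then known \cite{BF}, \cite{Liu}, and it tends to the Hodge polygon as $p\to\infty$. This convergence is the one-variable case of a conjecture of Wan \cite{Wan}, and was first proved for polynomials by Zhu \cite{Zh1}. Blache \cite{Bl1} carried it over to direct sums of segments; for other polytopes, see the preprints \cite{Zh2} and \cite{Re2}. Blache also points out how hard it is to follow $\NP_q(f)$ as $f$ varies, and this is our starting point.

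When $p$ is fixed and $d$ is large, the results of Scholten--Zhu \cite{SZ} and Blache \cite{Bl2}, \cite{Bl3} describe the first slope and the first vertex. These account for a vanishing proportion of the roots. There is also a new difficulty: if $q$ is fixed, a dense open set need not contain most of the points of $\M$, so the generic polygon need not be the typical one. Statistical questions of this kind on the $p$-adic invariants of curves were raised by Cais, Ellenberg and Zureick-Brown \cite{CEZ}. They have been answered in some families for ordinarity \cite{Sa} and for the $a$-number \cite{GTW}.

\medskip

We determine the limiting distribution of the slopes, over every finite field. It is the probability measure
\begin{equation}\label{mu}
\mu_p=\Big(1-\frac1p\Big)^2\sum_{n\geq1}\frac{n}{p^n}\sum_{0<j<n(p-1)}\delta_{\frac{j}{n(p-1)}}.
\end{equation}
In other words, if $s\in(0,1)$ is rational and $b$ is the denominator of $(p-1)s$, then
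$$\mu_p(\{s\})=\Big(1-\frac1p\Big)^2\frac{b\,p^b}{(p^b-1)^2}.$$
Choose $f$ uniformly at random in $\M$, and let $d\to\infty$. We prove the following.
\begin{itemize}
\item[\it i/] For each rational $s\in(0,1)$, with probability tending to $1$, the side of slope $s$ of $\NP_q(f)$ is contained in that of $\GNP(\Delta,p)$. The difference of their lengths is bounded in probability (Theorem \ref{side}).
\item[\it ii/] The measure $\frac1V\sum\delta_{s_i}$ tends in probability to $\mu_p$, for the total variation distance (Theorem \ref{law}).
\end{itemize}
Thus all but $o(V)$ of the slopes of almost every $f$ are determined exactly. For example, when $q$ is even, almost every hyperelliptic curve $y^2+y=f(x)$ of large genus, with $f\in\M$, has asymptotically $2/9$ of its slopes equal to $1/2$, and $6/49$ of them equal to $1/3$. As $p\to\infty$ the term $n=1$ dominates in (\ref{mu}), and $\mu_p$ tends weakly to Lebesgue measure, in agreement with Wan's conjecture. In several variables we obtain the corresponding law only for sums of polynomials in separate variables, and we do not treat multiplicative twists.

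The proof has three steps. We first normalize Dwork's operator by a weight adapted to the slope under study, built from a Sturmian sequence. The underlying invariant sets of $y\mapsto py$ on $\R/\Z$ are classical \cite{BS}, \cite{BD}, and Bousch \cite{Bo} showed that such sets solve an optimization problem for the doubling map. The idea of improving the Hodge bound by using the integrality of valuations already appears in \cite{Zh1}, \cite{BF} and \cite{Re1}. Next we count the vectors in the kernel of the reduced operator, as one does for random matrices over a finite field. A small kernel does not bound the valuation of the determinant, since one elementary divisor could be very large. The last step excludes this, by means of the coefficients of $f$ which do not occur in the reduced operator.

\medskip

Section \ref{weights} constructs the weights, and Section \ref{sums} applies them to Dwork's trace formula. In Section \ref{generic} we count kernel vectors, which gives the generic polygon along the way. Section \ref{one} proves {\it i/}. Section \ref{all} proves {\it ii/}, and applies it to curves and to direct sums.

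\section{Sturmian weights.}\label{weights}

In this section we fix a real number $\lambda$ with $0<\lambda<p-1$, and attach to it a weight on the exponents. The inequality $d\geq d'$ is not used here or in Section \ref{sums}. So when $d'>0$, each statement about positive exponents has a mirror image for negative ones, obtained by replacing $f(x)$ with $f(1/x)$.

\begin{defi}
For $t\in\R$ we set
$$X_\lambda(t)=(p-1)\sum_{n\geq0}\frac{\lfloor t+n\lambda\rfloor}{p^{n+1}}.$$
\end{defi}

This function satisfies
\begin{equation}\label{fe}
X_\lambda(t+1)=X_\lambda(t)+1,\qquad pX_\lambda(t)=(p-1)\lfloor t\rfloor+X_\lambda(t+\lambda).
\end{equation}

For the rest of the section $\lambda$ is irrational, and we write $X=X_\lambda$. Then $X$ is strictly increasing and right continuous. Its discontinuities are the points of $\Z-n\lambda$ for $n\geq0$, where it jumps by $(1-1/p)p^{-n}$. The intervals $[X(t^-),X(t)]$ partition $\R$, and we define $\Phi:\R\to\R$ by
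$$\Phi(y)=t\quad\text{for }y\in[X(t^-),X(t)].$$
The function $\Phi$ is nondecreasing, $\Phi(y+1)=\Phi(y)+1$, and $\Phi(y)\leq t$ if and only if $y\leq X(t)$.

Write $\Phi^{-1}(0)=[-\theta',\theta]$, so that $\theta+\theta'=1-1/p$. Since $\lfloor n\lambda\rfloor+\lfloor n(p-1-\lambda)\rfloor=n(p-1)-1$ for $n\geq1$, we have
\begin{equation}\label{theta}
\theta=(p-1)\sum_{n\geq1}\frac{\lfloor n\lambda\rfloor}{p^{n+1}}>0,\qquad \theta'=(p-1)\sum_{n\geq1}\frac{\lfloor n(p-1-\lambda)\rfloor}{p^{n+1}}>0.
\end{equation}

\begin{lem}\label{sign}
For $y\geq0$, the number $\Phi(py)-\Phi(y)-\lambda$ is negative if $y<\theta$, zero if $\theta\leq y\leq\theta+1/p$, and positive if $y>\theta+1/p$.
\end{lem}

\begin{proof}
We have $p\theta=X(\lambda)$, and $X$ is continuous at $\lambda$. Hence $\Phi(p\theta)=\lambda$, and $\Phi(py)<\lambda$ for $y<\theta$. This settles the case $y\leq\theta$, and also the case $y=\theta+1/p=X(1^-)$. If $\theta<y<\theta+1/p$, then $t=\Phi(y)$ lies in $(0,1)$. By (\ref{fe}), multiplication by $p$ maps $\Phi^{-1}(t)$ onto $\Phi^{-1}(t+\lambda)$, so the number is zero.

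In the last case write $y=y_0+i/p$ with $\theta<y_0\leq\theta+1/p$ and $i\geq1$ an integer. Then $\Phi(py)-\lambda=\Phi(y_0)+i$. If $i=1$, we have $y\leq\theta+1$, so $\Phi(y)\leq1<\Phi(y_0)+1$. If $i\geq2$, then $\Phi(y)\leq\Phi(y_0)+\lceil i/p\rceil<\Phi(y_0)+i$.
\end{proof}

Put $\Phi_d(y)=\Phi(y/d)$ and $J=\{y\in\Z,\ 0\leq\Phi_d(y)<1\}$. This is the set of integers in $[-\theta'd,(\theta+1/p)d)$, a system of representatives of $\Z/d\Z$. Let $\tau$ be the permutation of $J$ induced by multiplication by $p$, and $J_+$ the set of positive elements of $J$. For $n\geq0$, let $G_n$ be the closed real interval on which $\Phi_d$ equals the fractional part of $-n\lambda$. Thus $G_0=[-\theta'd,\theta d]$, and $G_n$ has length
$$|G_n|=(1-1/p)\,p^{-n}d.$$

\begin{lem}\label{gaps}
\begin{itemize}
\item[\it i/] The set $J$ is the disjoint union of the $G_n\cap\Z$ for $0\leq n<d$. Neither $\theta d$ nor $(\theta+1/p)d$ is an integer.
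\item[\it ii/] For $n\geq1$, the restriction of $\tau$ to $G_n\cap\Z$ is given by the affine map of ratio $p$ from $G_n$ onto $G_{n-1}$.
\item[\it iii/] For $u\in J_+$ we have $\tau(u)=pu-j_ud$ with $0\leq j_u\leq p-1$.
\end{itemize}
\end{lem}

\begin{proof}
If $y\in J\setminus G_0$, then $\Phi_d(\tau(y))\equiv\Phi_d(y)+\lambda \pmod \Z$ by Lemma \ref{sign}. As $\lambda$ is irrational, every cycle of $\tau$ meets $G_0$. If $\tau^n(y)$ is the first iterate of $y$ in $G_0$, then $n<d$ and $y\in G_n$. In particular $\Phi_d$ takes no value in $\Z+\lambda$ at an integer. It does take such values at $p\theta d$ and $(p\theta+1)d$, and {\it i/} follows. Assertion {\it ii/} comes from (\ref{fe}). For {\it iii/}, note that $-d<pu-\tau(u)<(p\theta+1+\theta')d\leq pd$.
\end{proof}

For $u\in J$, let $\omega(u)$ be the first of $\tau(u),\tau^2(u),\dots$ which lies in $G_0$. On $G_0\cap\Z$ this is the first return map of a permutation, so it is injective there.

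Let $I=\Z$ if $d'>0$, and $I=\Z_{\geq0}$ if $d'=0$. The usual weight of $u\in I$ is $\|u\|=u/d$ for $u\geq0$, and $\|u\|=-u/d'$ for $u<0$.

\begin{defi}
The Sturmian weight of $u\in I$ is $\varphi(u)=\Phi(\|u\|)$. We set
$$e(u)=\varphi(pu)-\varphi(u)-\lambda,$$
and we call $u$ low, critical or high according as $e(u)$ is negative, zero or positive. The set of low exponents is denoted by $A$.
\end{defi}

By the two lemmas, $A=\{u\in I,\ \|u\|<\theta\}$. The weight $\varphi$ vanishes on $A$, and takes values in $(0,1)$ on the critical exponents. The positive exponents which are not high form the set $J_+$, and the critical ones among them are the integers in the $G_n$ with $n\geq1$. Finally, $\varphi(v)\geq\Phi_d(v)$ for every $v\in I$.

\section{Exponential sums.}\label{sums}

We shall read a polygon from its supporting lines. If $\Pi$ is a convex polygon starting at the origin, with slopes $s_1,\dots,s_V$, set
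$$\Pi^*(\lambda)=\min_x\big((p-1)\Pi(x)-\lambda x\big)=\sum_i\min\big(0,(p-1)s_i-\lambda\big).$$
Let $x_-(\Pi,s)$ and $x_+(\Pi,s)$ be the numbers of slopes $<s$ and $\leq s$ respectively. The side of slope $s$ is the part of $\Pi$ above $[x_-,x_+]$; it may be a single point. The right derivative of $\Pi^*$ at $(p-1)s$ is $-x_+(\Pi,s)$.

Complex conjugation fixes the only prime of $\Q(\zeta)$ above $p$. So the slopes of the roots of modulus $\sqrt q$ are symmetric about $1/2$. For $\Pi=\NP_q(f)$ or $\GNP(\Delta,p)$, and $0<s<1$, this gives
\begin{equation}\label{sym}
x_-(\Pi,s)+x_+(\Pi,1-s)=\begin{cases}V&\text{if }d'>0,\\ V+1&\text{if }d'=0.\end{cases}
\end{equation}

\medskip

We recall Dwork's trace formula \cite{AS}, \cite{LW}. Let $E(T)\in\Z_p[[T]]$ be the Artin--Hasse series; it agrees with $\exp T$ in degrees $<p$. Let $\pi$ be the uniformizer of $\Z_p[\zeta]$ such that $E(\pi)=\zeta$, and normalize the valuation by $\ord\pi=1$. Let $\sigma$ be the Frobenius of $\Z_q$, extended so as to fix $\zeta$. With $\widehat a_i$ the Teichm\"uller lift of $a_i$, write
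$$F(x)=\prod_iE(\pi\widehat a_ix^i)=\sum_yF_yx^y.$$
The formula $(\alpha g)_u=\sigma^{-1}\big(\sum_vF_{pu-v}g_v\big)$ defines a completely continuous $\Q_p(\zeta)$-linear operator on a Banach space of series $\sum_{u\in I}g_ux^u$ over $\Q_q(\zeta)$, and
$$L(f;T)=D(T)/D(qT),\qquad D(T)=\det\nolimits_{\Q_q(\zeta)}(1-T\alpha^a).$$
Thus $D(T)=\prod_{i\geq0}L(f;q^iT)$ has coefficients in $\Z_p[\zeta]$, and it has the same slopes $<1$ as $L(f;T)$. The trace of $\alpha^n$ over $\Q_p(\zeta)$ vanishes unless $a$ divides $n$, so $\det_{\Q_p(\zeta)}(1-T\alpha)=D(T^a)$.

\medskip

Fix an irrational $\lambda\in(0,p-1)$. Complete $\Q_p(\zeta)(z)$ for the Gauss valuation with $\ord z=-\lambda$, and let $\OO$ be the valuation ring. Its residue field is $\F_p$. For $\gamma=i+n\lambda$ in the value group $\Z+\lambda\Z$, put $\varpi^\gamma=\pi^iz^{-n}$. Since the slopes are rational, we have
$$\ord\det\nolimits_{\Q_p(\zeta)}(1-z\alpha)=a\,\NP_q(f)^*(\lambda).$$
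A Fredholm determinant is the limit of its finite truncations \cite{Se}, and $\M$ is finite. So this equality remains true, for all $f\in\M$, when the matrix is restricted to a large enough finite set $I_0\subset I$. We take $I_0$ to contain all low and critical exponents.

Multiply column $v$ of the truncated matrix of $1-z\alpha$ by $\varpi^{\varphi(v)}$, and divide row $u$ by $\varpi^{\min(\varphi(u),\,\varphi(pu)-\lambda)}$. With $e^\pm=\max(\pm e,0)$, we obtain the operator $M=M(f)$ given by
$$(Mg)_u=\varpi^{e^-(u)}g_u-\varpi^{e^+(u)}\sigma^{-1}\Big(\sum_{v\in I_0}B_{uv}g_v\Big),\qquad B_{uv}=\varpi^{\varphi(v)-\varphi(pu)}F_{pu-v}.$$
By construction,
\begin{equation}\label{det}
\ord\det M=a\Big(\NP_q(f)^*(\lambda)+\sum_{u\in I}e^-(u)\Big).
\end{equation}

The coefficient $F_{pu-v}$ is a $\Z_p$-linear combination of products $\pi^j\widehat a_{i_1}\cdots\widehat a_{i_j}$ with $i_1+\dots+i_j=pu-v$. We call the contribution of such a product to $B_{uv}$ a {\it term of degree $j$}. Its valuation is at least $j+\varphi(v)-\varphi(pu)$.

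\begin{lem}\label{terms}
Consider a term of degree $j$ of $B_{uv}$.
\begin{itemize}
\item[\it i/] Suppose $u>0$, and put $w=pu-jd$. Then $\sum_l(d-i_l)=v-w$, and the term has valuation at least
$$\varphi(v)-\Phi_d(w)\ \geq\ \Phi_d(v)-\Phi_d(w)\ \geq\ 0.$$
\item[\it ii/] Suppose $u\leq0$. Then the term is integral. If some $i_l$ is positive, its valuation is at least $1$.
\end{itemize}
In particular $M$ is an $\OO$-linear endomorphism of $(\OO\otimes_{\Z_p}\Z_q)^{I_0}$.
\end{lem}

\begin{proof}
For {\it i/}, note that $\varphi(pu)-j=\Phi_d(w)$, and that $v\geq w$ since each $i_l\leq d$. For $u=0$ the valuation is at least $j$. For $u<0$, integrality is the mirror image of {\it i/}. If moreover some $i_l$ is positive, then $v-pu\leq(j-1)d'$, whence $\varphi(pu)-(j-1)\leq\Phi(-v/d')\leq\varphi(v)$.
\end{proof}

The reduction $\overline M$ is an $\F_p$-linear endomorphism of $\F_q^{I_0}$. To describe it, put $\beta_i=a_{d-i}$ for $0\leq i<d$. For $0\leq j<p$ and $i<d$, let $c_j(i)$ be the coefficient of $x^{jd-i}$ in $f^j/j!$. It vanishes for $i<0$, it is nonzero for $i=0$, and it depends only on $\beta_0,\dots,\beta_i$. Moreover
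\begin{equation}\label{lin}
c_j(i)=\frac{\beta_0^{j-1}}{(j-1)!}\,\beta_i+(\text{a polynomial in }\beta_0,\dots,\beta_{i-1})\qquad(i,j\geq1).
\end{equation}

\begin{lem}\label{red}
We have $(\overline Mg)_u=g_u$ when $u$ is high. Suppose that $g$ vanishes at the high exponents. Then $(\overline Mg)_u$ equals $g_u-(Bg)_u$ when $u$ is critical, and $-(Bg)_u$ when $u$ is low. Here $(Bg)_0=\sigma^{-1}g_0$, and for $u\in J_+$,
\begin{equation}\label{B}
(Bg)_u=\sigma^{-1}\Big(\sum_vc_{j_u}(v-\tau(u))\,g_v\Big),
\end{equation}
where $v$ runs over $A$ if $\tau(u)\in G_0$, and over $G_n\cap\Z$ if $\tau(u)\in G_n$ with $n\geq1$. For negative $u$ the mirror formula holds.
\end{lem}

\begin{proof}
Only (\ref{B}) needs an argument. Let $v$ be low or critical. By Lemma \ref{terms}, a term of $B_{uv}$ can survive reduction only if $\varphi(v)=\Phi_d(v)=\Phi_d(w)$. This common value lies in $[0,1)$, so $w\in J$. Hence $w=\tau(u)$, $j=j_u$, and $v$ is in the stated range. Conversely, for $v$ in that range we have $\varpi^{\varphi(v)-\varphi(pu)}\pi^{j_u}=1$. As $j_u<p$, the terms of degree $j_u$ then reduce to $c_{j_u}(v-\tau(u))$.
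\end{proof}

Call $g$ {\it admissible} if $(\overline Mg)_u=0$ for all $u\notin A$. If $u\in G_n$ with $n\geq1$, the equation $g_u=(Bg)_u$ expresses $g_u$ by coordinates in $G_{n-1}$, or in $A$ when $n=1$. So every vector of $\F_q^A$ has a unique admissible extension, which depends on $f$. For a nonzero admissible $g$, let $\tp(g)$ be the largest $v\in A$ such that $g_v\neq0$.

\begin{lem}\label{tri}
Fix a nonzero vector of $\F_q^A$, and let $g$ be its admissible extension. Let $u\in J_+$ and $i=\tp(g)-\omega(u)$, so that $i<d$. Then $(Bg)_u$ is zero if $i<0$, and nonzero if $i=0$. If $i\geq0$, it depends only on $\beta_0,\dots,\beta_i$. If $i>0$ and $pu>\theta d$, it is a bijective function of $\beta_i\in\F_q$ when $\beta_0,\dots,\beta_{i-1}$ are fixed.
\end{lem}

\begin{proof}
We use induction on the $n$ such that $\tau(u)\in G_n$. If $n=0$, then $\omega(u)=\tau(u)$. The summand $v=\tp(g)$ of (\ref{B}) is $c_{j_u}(i)g_v$, and the other nonzero summands involve $c_{j_u}(i')$ with $i'<i$. The condition $pu>\theta d$ gives $j_u\geq1$, and we conclude by (\ref{lin}).

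Let $n\geq1$ and $w=\tau(u)$. For $v\in G_n\cap\Z$ we have $g_v=(Bg)_v$, $pv>\theta d$, and $\omega(v)=\omega(u)+p^n(v-w)$. By induction, the summand $c_{j_u}(0)g_w$ has all the stated properties. A summand $c_{j_u}(v-w)g_v$ with $v>w$ vanishes unless $p^n(v-w)\leq i$. In that case both of its factors depend only on $\beta_0,\dots,\beta_{i-1}$.
\end{proof}

\section{Generic behaviour.}\label{generic}

From now on, probabilities and expectations refer to the uniform measure on $\M$. Our aim in this section is the following formula.

\begin{theo}\label{gnp}
For every irrational $\lambda\in(0,p-1)$,
$$\GNP(\Delta,p)^*(\lambda)=-\sum_{u\in I}e^-(u)=-\lambda-\int_0^\lambda\Big(\Big\lfloor\frac{dX_\lambda(t)}p\Big\rfloor+\Big\lfloor\frac{d'X_\lambda(t)}p\Big\rfloor\Big)dt.$$
\end{theo}

It rests on a count of kernel vectors, which we shall need again in the next section. If $pu\in A$, the equation $(Bg)_u=0$ says that $g_{pu}=0$. The other low exponents form the set $U^+=\{u,\ \theta d/p<u<\theta d\}$ and its mirror image $U^-$, which is empty if $d'=0$. So the set $A^*=A\setminus p\Z$ has $|U^+|+|U^-|$ elements.

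If $u\in U^+$, the last step from $u$ to $\omega(u)$ starts at some $y\in J_+$ with $py>\theta d$. Hence $\omega(u)=py-j_yd$ with $1\leq j_y<p$, and $\omega(u)$ is prime to $p$.

For $Z\subset U^+$, put
$$K_Z=\{g\in\F_q^{I_0},\ (\overline Mg)_u=0\text{ for all }u\notin Z\},\qquad R^+=\omega(U^+\setminus Z).$$
Let $\nu(v)$ be the number of elements of $A^*\setminus R^+$ greater than $v$.

\begin{propo}\label{moment}
The expected number of nonzero $g\in K_Z$ with $\tp(g)=v$ is zero unless $v\in A^*\setminus R^+$. In that case it is at most $(1-1/q)\,q^{|Z|-\nu(v)}$. Consequently the expectation of $|K_Z|-1$ is less than $q^{|Z|}$.
\end{propo}

\begin{proof}
The elements of $K_Z$ are the admissible extensions of the vectors supported on $A^*$ which satisfy $(Bg)_u=0$ for $u\in(U^+\setminus Z)\cup U^-$. Let $R^-$ be the mirror analogue of $\omega(U^+)$. Let $\nu'(v')$ be the number of elements of $A^*\setminus R^-$ less than $v'$.

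Fix a nonzero vector supported on $A^*$, and let $v'\leq v$ be the extreme points of its support. By Lemma \ref{tri}, the equations indexed by $U^+\setminus Z$ cannot all hold if $v\in R^+$. Otherwise, those with $\omega(u)>v$ hold automatically. Each remaining one prescribes $\beta_{v-\omega(u)}$ in terms of the preceding $\beta_i$, and the indices $v-\omega(u)$ are distinct. So these equations hold with probability $q^{-n^+}$, where $n^+$ is the number of elements of $R^+$ less than $v$.

The equations indexed by $U^-$ involve only the $a_i$ with $i<0$, so they are independent of the previous ones. They are impossible if $v'\in R^-$. Otherwise they hold with probability $q^{-n^-}$, where $n^-$ is the number of elements of $R^-$ greater than $v'$.

Assume $v\notin R^+$ and $v'\notin R^-$, and put $n=|A^*\cap[v',v]|$. The elements of $R^+$ greater than $v$ lie in $A^*$, as do the elements of $R^-$ less than $v'$. Hence
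$$n-n^+-n^-=|A^*|-|R^+|-|R^-|-\nu(v)-\nu'(v')=|Z|-\nu(v)-\nu'(v').$$
The number of vectors with these extreme points is $(1-1/q)^2q^n$ if $v'<v$, and $(1-1/q)q^n$ if $v'=v$. Summing over $v'$, we bound the expectation by
$$\Big(1-\frac1q\Big)q^{|Z|-\nu(v)}\Big(\sum_{0\leq i<\nu'(v)}\Big(1-\frac1q\Big)q^{-i}+q^{-\nu'(v)}\Big)=\Big(1-\frac1q\Big)q^{|Z|-\nu(v)}.$$
The last assertion follows because $\nu$ is injective on the finite set $A^*\setminus R^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gnp}]
By (\ref{det}) and Lemma \ref{terms}, we have $\NP_q(f)^*(\lambda)\geq-\sum e^-(u)$ for all $q$ and $f$. Proposition \ref{moment} with $Z=\emptyset$ gives an $f$ for which $\overline M$ is invertible, and then equality holds. This proves the first equality. For the second, $e^-(0)=\lambda$ and
$$\sum_{u>0}e^-(u)=\sum_{u>0}\max\big(0,\lambda-\Phi_d(pu)\big)=\int_0^\lambda\#\{u>0,\ \Phi_d(pu)\leq t\}\,dt.$$
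The integrand is $\lfloor dX_\lambda(t)/p\rfloor$. The negative exponents are treated in the same way.
\end{proof}

\begin{coro}\label{length}
Let $s\in(0,1)$ be rational, and $b$ the denominator of $(p-1)s$. The side of slope $s$ of $\GNP(\Delta,p)$ has horizontal length
$$V\mu_p(\{s\})+O\big(p\,(b+\log d)^2\big),$$
with an absolute implied constant.
\end{coro}

\begin{proof}
Theorem \ref{gnp} reads $\GNP(\Delta,p)^*(\lambda)=-\lambda-VQ(\lambda)+W_d(\lambda)+W_{d'}(\lambda)$. Here $W_d(\lambda)$ is the integral over $[0,\lambda]$ of the fractional part of $dX_\lambda(t)/p$, and
$$Q(\lambda)=\frac1p\int_0^\lambda X_\lambda(t)\,dt=\Big(1-\frac1p\Big)^2\sum_{n\geq1}p^{-n}\int_0^{n\lambda}\lfloor t\rfloor\,dt.$$
The right derivative of $Q$ at $\lambda_0=(p-1)s$ is
$$\Big(1-\frac1p\Big)^2\sum_{n\geq1}np^{-n}\lfloor n\lambda_0\rfloor=\mu_p([0,s]).$$

We now compare $W_d(\lambda_0+\varepsilon)$ with $W_d(\lambda_0)$, for small $\varepsilon>0$. Put $k_n(t)=\lfloor t+n\lambda_0+n\varepsilon\rfloor-\lfloor t+n\lambda_0\rfloor$. This is a nonnegative integer, and its integral over $[0,\lambda_0]$ is at most $pn\varepsilon$. The difference $\xi=X_{\lambda_0+\varepsilon}(t)-X_{\lambda_0}(t)$ satisfies $0\leq\xi\leq\sum p^{-n}k_n(t)$. By (\ref{fe}), $(p^b-1)X_{\lambda_0}(t)$ is an integer. So the integer part of $dX_\lambda(t)/p$ is the same at $\lambda_0$ and $\lambda_0+\varepsilon$ whenever $p^bd\xi<1$. In all cases, the fractional part changes by at most
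$$\min(1,p^bd\xi)\leq\sum_n\min(1,dp^{b-n})\,k_n(t).$$
Integrating, we get $W_d(\lambda_0+\varepsilon)-W_d(\lambda_0)=O(p\varepsilon(b+\log d)^2)$, and the same bound holds for $W_{d'}$. Therefore
$$x_+(\GNP(\Delta,p),s)=V\mu_p([0,s])+O\big(p\,(b+\log d)^2\big).$$
We conclude by (\ref{sym}), since $\mu_p$ is symmetric about $1/2$ and has total mass $(1-1/p)^2\sum np^{-n}(n(p-1)-1)=1$.
\end{proof}

\section{Asymptotic behaviour, a single slope.}\label{one}

Here we fix a rational number $s\in(0,1)$, and denote by $b$ the denominator of $\lambda_0=(p-1)s$. We are going to prove the following result, which is uniform in $q$.

\begin{theo}\label{side}
Let $m\geq1$ be an integer such that $d\geq p^{7bm}$. With probability at least $1-8(3/4)^m$, the side of slope $s$ of $\NP_q(f)$ is obtained from that of $\GNP(\Delta,p)$ by removing, at each end, a piece of horizontal length at most $bm^2$.
\end{theo}

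We apply the previous sections with $\lambda=\lambda_0+\varepsilon$, where $\varepsilon>0$ is irrational and small enough in terms of $q$, $\Delta$, $s$ and $m$. Put $\delta=b\varepsilon$ and $P=p^{b+2}$. Both $\lambda_0$ and $p-1-\lambda_0$ are at least $1/b$, so the summands $n=b+1$ in (\ref{theta}) are nonzero. With the hypothesis on $d$, this gives
\begin{equation}\label{size}
\theta\geq1/P,\qquad\theta'\geq1/P,\qquad\theta d>mP,\qquad|G_{mb}|>mP(1+p^{mb}).
\end{equation}

Equip $\F_q^{I_0}$ with the pairing $\langle h,g\rangle=\sum_u\Tr_{\F_q/\F_p}(h_ug_u)$. Let $K$ be the kernel of $\overline M$, and $K'$ the orthogonal of its image. For $h\in K'$ and $n\geq0$, let $\rho_n(h)$ be the distance from the left end of $G_n$ to the set
$$G_n\cap\{\tau(u),\ u\in J_+,\ h_u\neq0\}.$$
It is infinite if this set is empty.

\begin{defi}
We say that $f$ is spread if $\tp(g)>\theta d-mP$ for every nonzero $g\in K$, and $\rho_{kb}(h)\leq mPp^{mb}$ for every nonzero $h\in K'$ and all $1\leq k\leq m$.
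\end{defi}

This property depends only on $\overline M$.

\begin{lem}\label{spread}
The polynomial $f$ is spread with probability at least $1-2q^{-m}$.
\end{lem}

\begin{proof}
We begin with $K$. Let $0<v<\theta d$ with $v\equiv d\pmod P$. Then $v\in A^*$, and we claim that $v\notin\omega(U^+)$. For $1\leq i\leq b+2$, the element $\tau^{-i}(v)$ is congruent modulo $d$ to the integer $d-(d-v)/p^i$, which lies in $(\theta d,d)$. So $\tau^{-i}(v)\notin U^+$. Moreover $\tau^{-(b+2)}(v)=-(d-v)/P$ lies in $G_0$, because $\theta'\geq1/P$. Thus the first return of the backward orbit of $v$ to $G_0$ is not in $U^+$, which proves the claim.

The interval $(\theta d-mP,\theta d)$ contains $m$ such integers $v$. By Proposition \ref{moment} with $Z=\emptyset$, the expected number of nonzero $g\in K$ with $\tp(g)\leq\theta d-mP$ is therefore at most $q^{-m}$.

We turn to $K'$, and first show that
\begin{equation}\label{prop}
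\rho_{n-1}(h)\leq p\,\rho_n(h)\qquad(h\in K',\ n\geq1).
\end{equation}
Assume $\rho_n(h)$ finite, and let $w=\tau(u)$ be the point which realizes it. Apply the relation $\langle h,\overline Mg\rangle=0$ to the vectors $g$ supported at $w$. By Lemma \ref{red} and the minimality of $w$, we get
$$\Tr(h_wg_w)=\Tr\big(h_u\sigma^{-1}(c_{j_u}(0)g_w)\big)\qquad\text{for all }g_w\in\F_q.$$
The right side is not identically zero, so $h_w\neq0$. Now (\ref{prop}) follows from Lemma \ref{gaps}~{\it ii/}.

Among the first $mP$ integers of $G_{mb}$ there are $m$ multiples of $P$. For each such multiple $w$, let $i\geq1$ be minimal with $w/p^i<\theta d$. Since $\theta\geq1/P$, we have $i\leq b+2$. So $u=w/p^i$ is an integer, and it lies in $U^+$. Its iterates under $\tau$ begin with the critical exponents $pu,\dots,p^iu=w$. Hence $\tau(u)$ lies in $G_{mb+i-1}$, within $p^{1-i}mP$ of the left end.

Before returning to $G_0$, an orbit meets $G_{mb}$ at most once. So these exponents $u$ form a set $Z$ with $m$ elements. If $h\in K'$ does not vanish on $Z$, then (\ref{prop}) gives $\rho_{kb}(h)\leq mPp^{mb}$ for $1\leq k\leq m$.

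It remains to bound the probability that a nonzero $h\in K'$ vanishes on $Z$. We always have $|K_Z|\geq q^m$. If such an $h$ exists, the equations defining $K_Z$ are dependent over $\F_p$, and $|K_Z|\geq2q^m$. By Proposition \ref{moment}, $|K_Z|-q^m$ has expectation less than $1$. So this happens with probability at most $q^{-m}$.
\end{proof}

We next locate the coefficients of $f$ which first occur in $M$ with valuation $\delta,2\delta,\dots,m\delta$. For $0\leq k\leq m$ put
$$H_k=\Phi_d^{-1}(-k\delta),\qquad\ell_k=\theta d-\min H_k.$$
We have $H_0=G_0$, and $H_k=G_{kb}-d$ for $k\geq1$. Each $H_k$ lies to the left of $H_{k-1}$, so
\begin{equation}\label{ell}
d/2\leq(1-1/p)d=\ell_0<\ell_1<\dots<\ell_m<d,\qquad\ell_k-\ell_{k-1}\geq|G_{mb}|.
\end{equation}

\begin{lem}\label{arc}
Let $1\leq k\leq m$, and let $v,w$ be integers with $v-w>\ell_{k-1}$. Then $\Phi_d(v)-\Phi_d(w)\geq k\delta$. If equality holds, then $w\in H_k$ and $v\in H_0$ after a common translation by a multiple of $d$.
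\end{lem}

\begin{proof}
Suppose that $\Phi_d(v)-\Phi_d(w)\leq k\delta$. By Lemma \ref{gaps} we can write
$$\Phi_d(v)=t_v-n_v\varepsilon,\qquad 0\leq n_v<d,\qquad t_v\in\Z-n_v\lambda_0,$$
and likewise for $w$. Since $t_v$ and $t_w$ lie in $\frac1b\Z$ and $\varepsilon$ is small, we have $t_v=t_w$. It follows that $n_w=n_v+k'b$ for an integer $0\leq k'\leq k$.

If $n_v\geq1$, the interval $[\Phi_d(w),\Phi_d(v)]$ contains no integer. Then $[w,v]$ does not meet $G_0+d\Z$, and $v-w\leq d/p\leq\ell_0$, a contradiction. So $n_v=0$, and after translation $v\in H_0$ and $w\in H_{k'}$. This gives $v-w\leq\ell_{k'}$, which forces $k'=k$.
\end{proof}

We call the $\beta_i$ with $\ell_{k-1}<i\leq\ell_k$ the {\it $k$-th block} of coefficients.

\begin{lem}\label{pert}
Let $1\leq k\leq m$. Let $\widetilde f$ be obtained from $f$ by adding $\eta_i\in\F_q$ to each $\beta_i$ of the $k$-th block. Then $M(\widetilde f)=M(f)+\varpi^{k\delta}Y$ with $Y$ integral. If $f$ is spread, and $g\in K$ and $h\in K'$ are nonzero, then $\langle h,\overline Yg\rangle$ is a nonzero $\F_p$-linear form in $\eta=(\eta_i)$.
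\end{lem}

\begin{proof}
Consider a term of $B_{uv}$ which involves a coefficient of the $k$-th block. We use Lemma \ref{terms}. If $u\leq0$, the valuation of the term is at least $1>k\delta$. If $u>0$, then $v-w>\ell_{k-1}$, and the valuation is at least $k\delta$ by Lemma \ref{arc}. So $Y$ is integral. The rows of $\overline Y$ with $u\leq0$ vanish, and so do the high rows, because of the factor $\varpi^{e^+(u)}$.

Let $u\in J_+$, and let $v$ be low or critical. For the term to have valuation exactly $k\delta$, we need $\varphi(v)=\Phi_d(v)$ and equality in Lemma \ref{arc}. As $0\leq\varphi(v)<1$, no translation occurs there. Hence
$$v\in A\cap G_0,\qquad w=\tau(u)-d\in H_k,\qquad j=j_u+1.$$
Conversely, these conditions give $\varpi^{\varphi(v)-\varphi(pu)}\pi^j=\varpi^{k\delta}$. They also give $\sum(d-i_l)=v-w<d\leq2\ell_0$. So the term has exactly one factor $\widehat\beta_i$ with $i>\ell_0$, and that factor comes from the linear term of $E$. The other factors have total degree $j_u<p$.

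The vector $g$ vanishes at the high exponents. Therefore $(\overline Yg)_u=0$ unless $u\in J_+$ and $\tau(u)\in G_{kb}$, in which case
$$(\overline Yg)_u=-\sigma^{-1}\Big(\sum_{v\in A\cap G_0}\ \sum_i\eta_i\,c_{j_u}(v-\tau(u)+d-i)\,g_v\Big).$$
The arguments of $c_{j_u}$ are less than $\ell_0$, so this expression is $\F_p$-linear in $\eta$.

Let $v_0=\tp(g)$, and let $\tau(u_0)$ be the point which realizes $\rho_{kb}(h)$. Put $i_0=v_0-\tau(u_0)+d$. Since $f$ is spread, $v_0$ is positive and
$$\ell_k-mP(1+p^{mb})\leq i_0\leq\ell_k.$$
By (\ref{size}) and (\ref{ell}), $\beta_{i_0}$ belongs to the $k$-th block. Take $\eta$ supported at $i_0$. Among the pairs $(u,v)$ with $h_ug_v\neq0$, only $(u_0,v_0)$ gives a nonnegative argument of $c_{j_u}$. Thus
$$\langle h,\overline Yg\rangle=-\Tr\big(h_{u_0}\sigma^{-1}(\eta_{i_0}c_{j_{u_0}}(0)g_{v_0})\big),$$
which is not identically zero.
\end{proof}

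Over the valuation ring $\OO$, the matrix $M$ is equivalent to a diagonal matrix. Let $r_k$ be the number of its elementary divisors of valuation greater than $k\delta$. Then $r_0=\dim_{\F_p}K$ and $r_0\geq r_1\geq\cdots$. The integer $r_k$ does not change when we add to $M$ a matrix whose entries have valuation greater than $k\delta$.

\begin{lem}\label{descent}
Let $1\leq k\leq m$, and fix all the coefficients of $f$ outside the $k$-th block. This fixes $\overline M$ and $r_{k-1}$. If $f$ is spread and $r_{k-1}>0$, then $r_k<r_{k-1}$ for at least half of the choices of the $k$-th block.
\end{lem}

\begin{proof}
The first assertion follows from Lemma \ref{pert}. Put $r=r_{k-1}$. We may assume that some choice $f$ has $r_k=r$. In suitable bases of the source and of the target, $M(f)$ is then diagonal, with two blocks $M_1$ and $M_2$. The diagonal entries of $M_1$ have valuation at most $(k-1)\delta$, and the $r$ diagonal entries of $M_2$ have valuation greater than $k\delta$.

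For any other choice $\widetilde f$, write $Y=(Y_{ij})_{1\leq i,j\leq2}$ in the same bases. The matrix $\varpi^{k\delta}M_1^{-1}$ is integral and reduces to zero. So row and column operations over $\OO$ turn $M(\widetilde f)$ into the direct sum of $M_1$ and
$$M_2+\varpi^{k\delta}Y_{22}-\varpi^{2k\delta}Y_{21}(M_1+\varpi^{k\delta}Y_{11})^{-1}Y_{12}=\varpi^{k\delta}Y',$$
where $Y'$ is integral with the same reduction as $Y_{22}$. Hence $r_k(\widetilde f)<r$ as soon as $\overline Y_{22}\neq0$.

Any given entry of $\overline Y_{22}$ has the form $\langle h,\overline Yg\rangle$, for nonzero vectors $g\in K$ and $h\in K'$ which do not depend on $\widetilde f$. By Lemma \ref{pert}, it is nonzero for a proportion $1-1/p$ of the choices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{side}]
Let $N_k$ be the random variable equal to $2^{r_k}$ if $f$ is spread and $r_k>0$, and to $0$ otherwise. We have $N_0\leq2(|K|-1)$, so $N_0$ has expectation at most $2$ by Proposition \ref{moment}. By Lemma \ref{descent}, the expectation of $N_k$ is at most $3/4$ times that of $N_{k-1}$. So the probability that $f$ is spread and $r_m>0$ is at most $(3/4)^m$.

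Proposition \ref{moment} also shows that $r_0>am$ with probability at most $q^{-m}$. With Lemma \ref{spread}, we find that $r_0\leq am$ and $r_m=0$ outside a set of probability at most $3q^{-m}+(3/4)^m\leq4(3/4)^m$.

For such an $f$ we have $\ord\det M\leq am\cdot m\delta$. By (\ref{det}) and Theorem \ref{gnp},
\begin{equation}\label{gap}
0\leq\NP_q(f)^*(\lambda_0+\varepsilon)-\GNP(\Delta,p)^*(\lambda_0+\varepsilon)\leq bm^2\varepsilon.
\end{equation}
Since $\M$ is finite, we could choose $\varepsilon$ so small that, for every $f\in\M$, both transforms are affine on $[\lambda_0,\lambda_0+\varepsilon]$, and their difference at $\lambda_0$ is either zero or greater than $(V+bm^2)\varepsilon$. Then (\ref{gap}) forces this difference to be zero, and gives
$$x_+(\GNP(\Delta,p),s)-x_+(\NP_q(f),s)\leq bm^2.$$
The two polygons have the same supporting line of slope $s$, and $\NP_q(f)$ lies above $\GNP(\Delta,p)$. So the side of the first is contained in that of the second, and we have just bounded the defect at the right end.

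The number $(p-1)(1-s)$ also has denominator $b$. The same argument for $1-s$, together with (\ref{sym}), bounds the defect at the left end outside another set of probability at most $4(3/4)^m$.
\end{proof}

\section{Asymptotic behaviour, all slopes.}\label{all}

Let $\mu_f=\frac1V\sum_i\delta_{s_i}$ be the distribution of the slopes of $\NP_q(f)$. For two atomic measures we write $\|\mu-\mu'\|=\sum_s|\mu(\{s\})-\mu'(\{s\})|$.

\begin{theo}\label{law}
There are constants $C,c>0$, depending only on $p$, with the following property. Put $\kappa=C\exp(-c\sqrt{\log d})$. For all $f\in\M$ outside a subset of proportion at most $\kappa$,
\begin{itemize}
\item[\it i/] we have $\|\mu_f-\mu_p\|\leq\kappa$;
\item[\it ii/] the polygons $\NP_q(f)$ and $\GNP(\Delta,p)$ agree outside a subset of $[0,V]$ of measure at most $\kappa V$.
\end{itemize}
\end{theo}

\begin{proof}
We may assume that $d$ is large in terms of $p$. Let $m$ be the largest integer with $p^{7m^2}\leq d$. Let $S$ be the set of rational $s\in(0,1)$ for which $(p-1)s$ has denominator at most $m$. It has at most $pm^2$ elements. By (\ref{mu}), its complement has $\mu_p$-measure at most $\sum_{n>m}n^2p^{1-n}$.

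With probability at least $1-8pm^2(3/4)^m$, the conclusion of Theorem \ref{side} holds for all $s\in S$. Corollary \ref{length} then gives
$$\mu_f(\{s\})=\mu_p(\{s\})+O_p\big((\log d)^2/d\big)\qquad(s\in S).$$
Both measures have mass $1$, so
$$\|\mu_f-\mu_p\|\leq2\sum_{s\in S}|\mu_f(\{s\})-\mu_p(\{s\})|+2\big(1-\mu_p(S)\big).$$
As $m$ has the order of magnitude of $\sqrt{\log d}$, this proves {\it i/}. The sides of $\NP_q(f)$ with slopes in $S$ lie on $\GNP(\Delta,p)$, and their total horizontal length is $V\mu_f(S)$. This proves {\it ii/}.
\end{proof}

We give three consequences. The numerator of the zeta function of the smooth projective curve $y^p-y=f(x)$ is the product of the $p-1$ Galois conjugates of $L(f;T)$, or of $L(f;T)/(1-T)$ when $d'=0$. These conjugates have the same Newton polygon, and we obtain the following.

\begin{coro}
As $d\to\infty$, the distribution of the slopes of the Jacobian of $y^p-y=f(x)$, for $f$ random in $\M$, tends in probability to $\mu_p$ for the norm $\|\cdot\|$. In particular, any finite set of rational numbers in $(0,1)$ occurs among the slopes of almost all of these Jacobians.
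\end{coro}

The next statement concerns a single tower of curves. It contrasts with the $\Z_p$-towers of Davis, Wan and Xiao \cite{DWX}, in which the slopes become uniformly distributed.

\begin{coro}
Let $C_d$ be the smooth projective curve whose function field is the compositum of the extensions $y^p-y=f(x)$ of $\F_q(x)$, for all $f\in x\F_q[x]$ of degree at most $d$. As $d\to\infty$, the distribution of the slopes of the Jacobian of $C_d$ tends to $\mu_p$ for the norm $\|\cdot\|$.
\end{coro}

\begin{proof}
Call a polynomial reduced if all its exponents are prime to $p$. The numerator of the zeta function of $C_d$ is the product of the $L(f;T)/(1-T)$ over the nonzero reduced $f$ of degree at most $d$. Those of degree less than $d/2$ contribute a vanishing proportion of the roots. Let $n$ be prime to $p$. Repeatedly replacing $c^px^{pi}$ by $cx^i$ maps the polynomials of degree $n$ in $x\F_q[x]$ onto the reduced ones of degree $n$. This map preserves $L$-functions, and its fibres all have the same size. So Theorem \ref{law} holds for the reduced polynomials of each degree $n\geq d/2$, and we conclude by averaging.
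\end{proof}

Finally we return to the direct sums of \cite{Bl1}.

\begin{coro}
Fix $n\geq1$. Let $f=f_1(x_1)+\dots+f_n(x_n)$, where the $f_i$ are independent random Laurent polynomials as above, attached to segments $[-d_i',d_i]$. When all the $d_i$ tend to infinity, the distribution of the slopes of the polynomial $L(f;T)^{(-1)^{n-1}}$, attached to the sums of $f$ over the $n$-dimensional torus, tends in probability to the convolution power $\mu_p^{*n}$ for the norm $\|\cdot\|$.
\end{coro}

\begin{proof}
We have $S_r(f)=\prod S_r(f_i)$. So the reciprocal roots for $f$ are the products of those for the $f_i$, and the distribution of the slopes is $\mu_{f_1}*\dots*\mu_{f_n}$. Its distance to $\mu_p^{*n}$ is at most $\sum\|\mu_{f_i}-\mu_p\|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
{\sc A. Adolphson, S. Sperber:} Exponential sums and Newton polyhedra: cohomology and estimates, {\it Ann. of Math.} {\bf 130} (1989), 367--406.

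\bibitem{Bl1}
{\sc R. Blache:} Polygones de Newton de certaines sommes de caract\`eres et s\'eries de Poincar\'e, arXiv preprint, February 2008.

\bibitem{Bl2}
{\sc R. Blache:} First vertices for generic Newton polygons, and $p$-cyclic coverings of the projective line, arXiv:0912.2051.

\bibitem{Bl3}
{\sc R. Blache:} Valuations of exponential sums and Artin--Schreier curves, arXiv:1502.00969.

\bibitem{BF}
{\sc R. Blache, \'E. F\'erard:} Newton stratification for polynomials: the open stratum, {\it J. Number Theory} {\bf 123} (2007), 456--472.

\bibitem{Bo}
{\sc T. Bousch:} Le poisson n'a pas d'ar\^etes, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 36} (2000), 489--508.

\bibitem{BD}
{\sc Y. Bugeaud, A. Dubickas:} Fractional parts of powers and Sturmian words, {\it C. R. Math. Acad. Sci. Paris} {\bf 341} (2005), 69--74.

\bibitem{BS}
{\sc S. Bullett, P. Sentenac:} Ordered orbits of the shift, square roots, and the devil's staircase, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 115} (1994), 451--481.

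\bibitem{CEZ}
{\sc B. Cais, J. S. Ellenberg, D. Zureick-Brown:} Random Dieudonn\'e modules, random $p$-divisible groups, and random curves over finite fields, arXiv:1201.0822.

\bibitem{DWX}
{\sc C. Davis, D. Wan, L. Xiao:} Newton slopes for Artin--Schreier--Witt towers, {\it Math. Ann.} {\bf 364} (2016), 1451--1468.

\bibitem{GTW}
{\sc D. Garton, J. L. Thunder, C. Weir:} The distribution of $a$-numbers of hyperelliptic curves in characteristic three, arXiv:2403.00120.

\bibitem{Ka}
{\sc N. M. Katz:} Slope filtration of $F$-crystals, {\it Ast\'erisque} {\bf 63} (1979), 113--164.

\bibitem{Liu}
{\sc C. Liu:} Generic exponential sums associated to Laurent polynomials in one variable, arXiv:0802.0271.

\bibitem{LW}
{\sc C. Liu, D. Wan:} $T$-adic exponential sums over finite fields, {\it Algebra Number Theory} {\bf 3} (2009), 489--509.

\bibitem{Re1}
{\sc R. Ren:} Generic Newton polygon for exponential sums in two variables with triangular base, arXiv:1701.00254.

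\bibitem{Re2}
{\sc R. Ren:} Asymptotic low slopes of toric exponential sums, arXiv:2610.25789.

\bibitem{Ro}
{\sc P. Robba:} Index of $p$-adic differential operators III. Applications to twisted exponential sums, {\it Ast\'erisque} {\bf 119--120} (1984), 191--266.

\bibitem{Sa}
{\sc S. Sankar:} Proportion of ordinarity in some families of curves over finite fields, arXiv:1904.12173.

\bibitem{SZ}
{\sc J. Scholten, H. J. Zhu:} Hyperelliptic curves in characteristic $2$, {\it Int. Math. Res. Not.} (2002), no. 17, 905--917.

\bibitem{Se}
{\sc J.-P. Serre:} Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques, {\it Publ. Math. IH\'ES} {\bf 12} (1962), 69--85.

\bibitem{Wan}
{\sc D. Wan:} Variation of $p$-adic Newton polygons for $L$-functions of exponential sums, {\it Asian J. Math.} {\bf 8} (2004), 427--472.

\bibitem{We}
{\sc A. Weil:} On some exponential sums, {\it Proc. Nat. Acad. Sci. USA} {\bf 34} (1948), 204--207.

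\bibitem{Zh1}
{\sc H. J. Zhu:} Asymptotic variation of $L$-functions of one-variable exponential sums, {\it J. Reine Angew. Math.} {\bf 572} (2004), 219--233.

\bibitem{Zh2}
{\sc H. J. Zhu:} Asymptotic variation of $L$-functions of exponential sums, arXiv:1211.5875.

\end{thebibliography}
\end{document}
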